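\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\cA{{\cal A}}\def\cE{{\cal E}}\def\cO{{\cal O}}\def\cK{{\cal K}}
\def\cP{{\cal P}}\def\cQ{{\cal Q}}\def\cW{{\cal W}}\def\cN{{\cal N}}
\def\CC{\mathbb C}\def\PP{\mathbb P}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\GG{\mathbb G}\def\LG{\mathbb{LG}}\def\JJ{\mathbb J}
\def\mm{\mathfrak m}\def\pp{\mathfrak p}\def\ph{\varphi}
\def\gr{{\rm gr}}\def\Aut{{\rm Aut}}
\newcommand\qed{{\hspace*{\fill}$\Box$}\medskip}
\newcommand\pf{\noindent{\em Proof.} }
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}
\title{On coverings of small degree of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}{\small{\sc Abstract}. {\em
Let $X$ be a rational homogeneous space of Picard number one. We show that a nonsingular covering of $X$ of degree at most $\dim X/80$ is a weighted complete intersection over $X$. Its associated vector bundle is then a direct sum of ample line bundles, and a Lefschetz theorem holds for its homotopy groups in all degrees below $\dim X$. The bound is optimal up to the value of the constant.}}\end{quote}

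\section{Introduction and main results}

By a {\em covering} we mean a finite surjective morphism $f:Y\to X$, of degree $d\ge2$, between nonsingular connected complex projective varieties. Let $n=\dim X$. The trace splits the algebra $\cA=f_*\cO_Y$ as
$$\cA=\cO_X\oplus\cE^*.$$
For $X=\PP^n$, Lazarsfeld \cite{laz} showed that $\cE$ is ample, and deduced that $H^i(X,\CC)\simeq H^i(Y,\CC)$ for $i\le n-d+1$. Debarre conjectured that $\cE$ is ample whenever $X=G/P$ is a rational homogeneous space of Picard number one. Grassmannians were treated in \cite{kim,man}. Kim and Manivel \cite{km} proved the conjecture for the lagrangian grassmannians $\LG_m$, and for the quadrics $\QQ_n$ with $3\le n\le6$. The general case is a recent theorem of Du and Fang \cite[Theorem 1.1]{df}:

\medskip\noindent{\em if $X=G/P$ has Picard number one, then $\cE(-1)$ is globally generated.}

\medskip The resulting Barth-Lefschetz theorem has content for $d\le n$. Our purpose is to describe the covering itself, in a range of the same order.

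Let $a_1,\ldots,a_r,b_1,\ldots,b_r$ be positive integers, and let $t_1,\ldots,t_r$ be the fiber coordinates on the total space of $\bigoplus_i\cO_X(a_i)$. We call $Y$ a {\em weighted complete intersection over $X$} if it is isomorphic over $X$ to a subscheme of such a total space with equations
$$G_j=g_j(t)+\sum_{a\cdot\alpha<b_j}s_{j\alpha}t^\alpha=0,\qquad1\le j\le r.$$
Here $s_{j\alpha}\in H^0(X,\cO_X(b_j-a\cdot\alpha))$, the polynomial $g_j\in\CC[t]$ is quasi-homogeneous of degree $b_j$ for the weights $a_i$, and the origin is the only common zero of the $g_j$. Our main result is the following.

\medskip\noindent{\bf Theorem A}. {\em Let $X$ be a rational homogeneous space of Picard number one, and $f:Y\to X$ a covering of degree $d\le\dim X/80$. Then $Y$ is a weighted complete intersection over $X$, and $\cE$ is a direct sum of ample line bundles:}
$$\cE\simeq\bigoplus_{w>0}\cO_X(w)^{\oplus d_w},\qquad1+\sum_{w>0}d_wq^w=\prod_{i=1}^r\frac{1-q^{b_i}}{1-q^{a_i}}.$$

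In this range the Barth-Lefschetz theorem no longer depends on $d$.

\medskip\noindent{\bf Theorem B}. {\em Under the same hypotheses, $f_*:\pi_i(Y)\to\pi_i(X)$ is bijective for $i<n$ and surjective for $i=n$. In particular, $f^*:H^i(X,\ZZ)\to H^i(Y,\ZZ)$ is an isomorphism for all $i<n$.}

\medskip For the most familiar spaces we get better constants.

\medskip\noindent{\bf Theorem C}. {\em The conclusions of Theorems A and B hold for $\LG_m$ if $m(m-3)\ge32d$, for $\PP^n$ if $n\ge16d+2$, for $\QQ_n$ if $n\ge16d+4$, and for the grassmannian $\GG_{a,a+b}$ if $(a-1)(b-1)>16d$.}

\medskip These bounds have the right order on every $X$: the conclusion of Theorem B can fail for $d=n$, and $\cE$ need not split for $d=n+1$ (section 5.4). We have not obtained the exact bound, which we expect to be $d\le n-2$. As in \cite{km}, the condition involves the dimension of $X$. General Barth type theorems on $G/P$ involve the rank of $G$, which can be as small as the square root of the dimension.

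The closest earlier results that we know concern particular degrees. Lazarsfeld \cite{laz} showed that triple coverings of $\PP^n$, $n\ge4$, embed in line bundles; see also Fujita \cite{fuj}. Casnati \cite{cas} studied quadruple coverings of $\PP^n$ for $n\ge5$. For subvarieties of projective space, the analogous problem goes back to Hartshorne, Barth and Van de Ven, and the optimal bound appears in \cite{deg}. Unlike such subvarieties, coverings of given degree do not form a bounded family.

The proof starts from a theorem of Schulze \cite{sch}: the connected automorphism group of a finite complete intersection is solvable. So $\cA$ is essentially filtered by line bundles along a subvariety where the fibers of $f$ are all isomorphic. The obvious bound for the codimension of such a subvariety is a Tjurina number, which can be of order $d\log d$. Section 2 contains the two local inequalities that give a bound linear in $d$. In section 3 we find, inside any large subvariety of $X$, one on which all line bundles are numerically proportional. In section 4 we extend filtrations from a subvariety to $X$. The theorems are proved in section 5.

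Throughout, $h=c_1(\cO_X(1))$ and $\equiv$ denotes numerical equivalence.

\section{On finite map germs}
\subsection{An order function}

Let $R=\CC\{x_1,\ldots,x_r\}$, with maximal ideal $\mm$. Let $\ph:(\CC^r,0)\to(\CC^r,0)$ be a finite germ of degree $d$, given by polynomials, and let $I=(\ph_1,\ldots,\ph_r)$. Following Lejeune-Jalabert and Teissier \cite{lt}, for $g\in R$ we put
$$\nu(g)=\sup\{w:\ |g|=O(|\ph|^w)\}.$$
We will work modulo the ideal
$$J=J(\ph)=\{g\in R:\ \nu(g)>1\}.$$
The ring $R$ is free of rank $d$ over $\CC\{\ph\}$. Let $T^d+e_1T^{d-1}+\cdots+e_d$ be the characteristic polynomial of $g$. Its roots are the values of $g$ on the fibers of $\ph$, so $\nu(g)=\min_i{\rm ord}(e_i)/i$.

\begin{lemm}\label{J}
{\rm(i)} We have $\mm^{d+1}\subset\mm I=I\cap J$. If $I\subset\mm^2$, then $J\subset\mm^2$.

{\rm(ii)} Every $\psi\in\ph+J^{\oplus r}$ is finite of degree $d$, and $J(\psi)=J$.

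{\rm(iii)} Among pairs $(\ph,g)$ of jets modulo $\mm^{d+1}$ with $\ph$ of degree $d$, the condition $g\in J(\ph)$ is Zariski closed.
\end{lemm}

\pf We have $\mm^d\subset I$. Moreover $\nu>0$ on $\mm$, and $\nu=1$ on nonzero linear combinations of the $\ph_j$. This gives (i). In (ii), $|\psi-\ph|=o(|\ph|)$, and Rouch\'e's theorem applies.

For (iii), lift jets to polynomials of degree at most $d$. The length of $R/I^k$ does not depend on $\ph$, so these quotients form vector bundles on the reduced variety of jets of degree $d$. Locally on this variety, a fixed set of monomials is a basis of $R$ over $\CC\{\ph\}$. The Taylor coefficients of the $e_i$ are therefore regular functions of $(\ph,g)$. The condition is that ${\rm ord}(e_i)>i$ for all $i$. \qed

Fix a general vector $c\in\CC^r$. It is not in the tangent cone of the branch locus. So for some $\varepsilon>0$ and all small $t\ne0$,
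\begin{equation}\label{ball}
\mbox{the preimage of the ball $B(tc,\varepsilon|t|)$ consists of $d$ disjoint sheets.}
\end{equation}
For a suitable $N$, set $t=u^N$ and $\Lambda=\CC\{u\}$. The solutions of $\ph(p)=tc$ then form a set $\Gamma\subset\Lambda^r$ of $d$ arcs. We normalize the valuation $v$ of $\Lambda$, and the length $\ell$ of $\Lambda$-modules, by $v(t)=\ell(\Lambda/t)=1$.

\begin{lemm}\label{line}
If $g\in R$ and $v(g(p))>1$ for all $p\in\Gamma$, then $g\in I+J$.
\end{lemm}

\pf We may suppose that $w=\nu(g)\le1$. Let $e_i^0$ be the homogeneous part of degree $iw$ of $e_i$. These are not all zero. Put $F=T^d+\sum e_i^0T^{d-i}$.

Over $ty$, with $y$ near $c$, the values of $t^{-w}g$ on the sheets (\ref{ball}) are holomorphic functions of $y$, bounded uniformly in $t$. They tend to zero at $y=c$. By Montel's theorem, the roots of $F$ are holomorphic near $c$ and vanish at $c$. Hence $e_i^0$ has multiplicity at least $i$ at $c$. This forces $w=1$, and each $e_i^0$ is invariant under translation by $c$. In particular $r\ge2$.

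Let $\Pi$ be a general plane containing $\CC c$, and $l$ an equation of this line in $\Pi$. Then $e_i^0|_\Pi\in\CC\,l^i$. The surface $\ph^{-1}(\Pi)$ is a complete intersection, smooth off the origin by Bertini's theorem, so it is normal. The exceptional curve $E$ of its normalized blow-up along $I$ is therefore connected. This curve is finite over $\PP(\Pi)$. By (\ref{ball}), the normalized blow-up is, near $[c]$, branched over the blow-up of $\Pi$ only along the exceptional line. So distinct components of $E$ do not meet over $[c]$.

The function $g/l$ is regular on $E$ away from $[c]$. It satisfies an equation with constant coefficients, so it is constant on each component, hence constant. Thus $F|_\Pi$ has a single root. As $\Pi$ is general, $F=(T+e_1^0/d)^d$, which means that $g+e_1^0(\ph)/d\in J$. \qed

\subsection{The key inequality}

Let $\Theta$ be the cokernel of the jacobian matrix $d\ph:R^{\oplus r}\to R^{\oplus r}$. The Tjurina number $\dim\Theta/I\Theta$ equals $\frac12d\log_2d$ for $\ph=(x_1^2,\ldots,x_r^2)$. Modulo $J$, the logarithm disappears.

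\begin{prop}\label{key}
We have $\dim\Theta/(I+J)\Theta\le4d$.
\end{prop}

\pf Let $R_c$ be the ring of the curve $\ph^{-1}(\CC c)$, and put $D=R_c\otimes_{\CC\{t\}}\Lambda=\bigoplus_{i<N}u^iR_c$. This is a free $\Lambda$-module, which evaluation embeds in $\Lambda^\Gamma$. Let $\kappa_p=v(\det d\ph(p))$. We need three facts.

(a) {\em Distinct $p,q\in\Gamma$ have a coordinate with $v(p_i-q_i)\le1$.} Indeed $\ph$ is Lipschitz, so the sheet (\ref{ball}) through $p$ contains a ball around $p$ of radius proportional to $|t|$.

(b) {\em If $g\in D$ vanishes on $\Gamma\setminus\{p\}$, then $v(g(p))\ge\kappa_p$.} Indeed $\sum_qg(q)/\det d\ph(q)$ belongs to $\Lambda$, because the trace of a holomorphic form is holomorphic.

(c) {\em $D\cap t^2\Lambda^\Gamma\subset(I+J)D$.} The left hand side is stable under $u\mapsto\zeta u$ for $\zeta^N=1$. So it is spanned by elements $u^ig$ with $i<N$ and $g\in R$, and Lemma \ref{line} applies to $g$.

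\smallskip Now choose $g_i\in D$ and $p_i\in\Gamma$ successively, so that $g_i$ vanishes at $p_1,\ldots,p_{i-1}$ and $w_i=v(g_i(p_i))$ is as small as possible. Stop when no choice with $w_i<2$ remains. Let $\Gamma'$ be the set of chosen arcs and $\Gamma''$ its complement. Let $D',D''$ be the images of $D$ in $\Lambda^{\Gamma'},\Lambda^{\Gamma''}$. The $t^{-w_i}g_i$ give a triangular basis of $\Lambda^{\Gamma'}$, so
\begin{equation}\label{indep}
t^2\Lambda^{\Gamma'}\subset D'.
\end{equation}
The kernel of $D\to D'$ lies in $t^2\Lambda^\Gamma$. By (c), $D'$ surjects onto $D/(I+J)D=R/(I+J)\otimes_\CC\Lambda/t$. Therefore
\begin{equation}\label{first}
\dim\Theta/(I+J)\Theta\le\ell(\Theta\otimes_RD')=\sum_{p\in\Gamma'}\kappa_p.
\end{equation}
The equality comes from the determinant of $d\ph$ on the free $\Lambda$-module $D'^{\oplus r}$.

Let $\mathfrak a\subset D'$ be the image of the kernel of $D\to D''$. By (\ref{indep}) and (b), every $g\in\mathfrak a$ has $v(g(p))\ge\kappa_p-2$ for all $p\in\Gamma'$. Hence
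\begin{equation}\label{second}
\sum_{p\in\Gamma'}(\kappa_p-2)\le\ell(\Lambda^{\Gamma'}/\mathfrak a)\le2|\Gamma'|+\ell(D'\otimes_DD'').
\end{equation}
The $D$-module $D''$ has a filtration with quotients $\Lambda_q=D/(x_1-q_1,\ldots,x_r-q_r)$, one for each $q\in\Gamma''$. By (\ref{indep}) and (a), the ideal of $D'$ generated by the $x_i-q_i$ contains $t^3$. So $\ell(D'\otimes_D\Lambda_q)\le3$, and $\ell(D'\otimes_DD'')\le3|\Gamma''|$. With (\ref{first}) and (\ref{second}), this gives the bound $4|\Gamma'|+3|\Gamma''|\le4d$. \qed

\subsection{Symmetries of complete intersections}

\begin{theo}[Schulze {\cite[Corollary 2]{sch}}; see also \cite{per}]\label{solv}
If a finite dimensional $\CC$-algebra $A$ is a product of local complete intersections, then the identity component of $\Aut(A)$ is solvable.
\end{theo}

Our second inequality concerns algebras with a one-parameter group of symmetries.

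\begin{lemm}\label{weights}
Let $A=R/(\psi_1,\ldots,\psi_r)$ have length $d$. Suppose that $\psi_j\in\mm^2$ is quasi-homogeneous of degree $b_j\ge0$, for some rational weights $a_i$ of the variables. Then $\sum_j\dim A_{<b_j}\le8d$.
\end{lemm}

\pf On a coordinate subspace of dimension $i$, at least $i$ of the $\psi_j$ are nonzero. Order the $a_i$ and the $b_j$ decreasingly. It follows that no $a_i$ is negative, that $a_i=0$ exactly when $b_i=0$, and that $b_i\ge2a_i$. The equations of positive degree form a regular sequence in a polynomial ring over $A_0$. So for $z>0$,
$$\frac1d\sum_w\dim A_w\,e^{-wz}=\prod_{a_i>0}\frac{a_i(1-e^{-b_iz})}{b_i(1-e^{-a_iz})}\le\prod_{a_i>0}\frac{1+e^{-b_iz/2}}2,$$
because $a/(1-e^{-az})$ increases with $a$. If $b_j>0$, take $e^{-b_jz/2}=1/3$. We get $\dim A_{<b_j}\le9(2/3)^jd$. The sum is thus at most $5d+9d\sum_{j\ge6}(2/3)^j<8d$. \qed

\section{Large subvarieties of homogeneous spaces}

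\noindent{\bf Definition}. An irreducible closed subvariety $Z\subset X$ is a {\em Lefschetz subvariety} if it satisfies two conditions. First, it has no nontrivial connected finite covering space. Second, every line bundle on its normalization whose rational first Chern class comes from $Z$ is numerically a rational multiple of $h$.

\medskip Connectedness theorems and Picard groups in small codimension are studied in \cite{fh,deb,ac,perrin}, and we borrow from this circle of ideas the comparison of $Z$ with its translates. A subvariety of $\LG_m$ of codimension $2m$ may have Picard number two, as $\PP^1\times\LG_{m-2}$ shows. We will therefore allow ourselves to shrink $Z$.

\subsection{Cotangent vectors}

In sections 3.1 and 3.2, $X$ is $\GG_{a,a+b}$, or $\LG_m$, or the spinor variety of $m$-planes. The group $G$ is the corresponding simply connected classical group. The {\em rank} $s$ of $X$ is $\min(a,b)$, $m$ or $\lfloor m/2\rfloor$, respectively.

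A cotangent vector $\xi$ at a subspace $W$ is an element of $\mathfrak g\simeq\mathfrak g^*$ with ${\rm im}\,\xi\subset W\subset\ker\xi$. The $G$-orbits in $T^*X$ are classified by the rank of $\xi$. For $\xi\ne0$, the variety
$$X_\xi=\{W'\in X:\ {\rm im}\,\xi\subset W'\subset\ker\xi\}$$
is of the same kind as $X$, with smaller rank. It may be a point, of rank zero. Its codimension $p$ equals the dimension of the space of matrices (rectangular, symmetric or skew) having the rank of $\xi$.

So the orbit $\Omega\subset T^*X$ of $(W,\xi)$ has dimension $n+p$. It maps onto a coadjoint orbit of dimension $2p$, with fibers the $X_\xi$. The symplectic form of $T^*X$ restricts on $\Omega$ to the pull-back of the Kirillov form. If $N^*$ is the conormal bundle of a smooth locally closed subvariety of $Z$, the image of $N^*\cap\Omega$ is therefore isotropic. Hence
\begin{equation}\label{iso}
\dim(N^*\cap\Omega)\le p+\max_\xi\dim(Z\cap X_\xi),
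\end{equation}
where $\xi$ runs over the coadjoint orbit.

\subsection{A Lefschetz type statement}

\begin{prop}\label{lef}
If $Z\subset X$ is irreducible and $2\dim Z>n+s$, then $Z$ contains a Lefschetz subvariety of dimension greater than $2\dim Z-n-s$.
\end{prop}

\pf Put $\delta=2\dim Z-n$. If a component $Z_1$ of some $Z\cap X_\xi$ has $2\dim Z_1-\dim X_\xi\ge\delta-1$, replace $(X,Z)$ by $(X_\xi,Z_1)$. The positive number $\delta-s$ does not decrease, so $X$ never becomes a point. We may thus assume that
\begin{equation}\label{spread}
2\dim(Z\cap X_\xi)-\dim X_\xi\le\delta-2
\end{equation}
whenever $\xi\neq0$ and $X_\xi$ meets $Z$. Taking $X_\xi$ to be a point shows that $\delta\ge2$. Since $\dim Z\ge\delta$, it suffices to prove that $Z$ is a Lefschetz subvariety.

Let $\pi:V\to Z$ be finite and surjective, with $V$ normal and irreducible. Consider
$$q:\cW=\{(g,x,y)\in G\times V\times V:\ g\pi(x)=\pi(y)\}\longrightarrow G.$$
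The variety $\cW$ is a bundle with fiber $P$ over $V\times V$. It is normal and irreducible of dimension $\dim G+\delta$, and $q$ is proper.

\smallskip{\bf First step: the critical locus.} Stratify $V$ by smooth strata $V_i$, \'etale over smooth locally closed subvarieties $Z_i$ of $Z$, so that ${\rm Sing}\,V$ is a union of strata. This stratifies $\cW$. Let $\Xi$ be the set of points where the restriction of $q$ to the stratum is not a submersion. At such a point, $g$ takes a nonzero conormal vector of some $Z_i$ to a conormal vector of some $Z_j$.

By (\ref{iso}) and (\ref{spread}), the conormal vectors in a given orbit $\Omega$ form a set of dimension at most $(n+p+\delta-2)/2$. The triples $(g,\eta,g\eta)$ with $\eta$ and $g\eta$ in this set thus have dimension at most $\dim G+\delta-2$. Since $\eta$ can be rescaled, $\Xi$ has codimension at least three in $\cW$.

So there is an open set $G^0\subset G$, with complement of codimension at least two, over which $\Xi$ has fibers of dimension at most $\delta-2$. For $g\in G^0$, the fiber $\cW_g$ has pure dimension $\delta$, and $q$ is smooth along it outside a subset of codimension two.

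\smallskip{\bf Second step: covering spaces.} Over $G^0$, every connected component of a fiber contains a smooth point of $q$. The finite part of the Stein factorization is thus \'etale over $G^0$. By purity and since $\pi_1(G)=1$, it is trivial. So all fibers of $q$ are connected, including $\cW_1=V\times_ZV$.

Given a finite \'etale cover $Z'\to Z$, take for $V$ the normalization of a component of $Z'$. The image of $V\times_ZV$ in $Z'\times_ZZ'$ is connected, so it lies in the diagonal. Our component thus maps bijectively to $Z$, and the cover has a section.

\smallskip{\bf Third step: the fibers over $G^0$.} From now on $V$ is the normalization of $Z$. Let $S\to V$ be a resolution which is an isomorphism over $V_{\rm reg}$. Define $\widetilde\cW$ like $\cW$, with $S$ in place of $V$. It is smooth over a dense open set $G^1\subset G^0$, with connected fibers.

For $g\in G^0$, a general linear section of $\cW_g$ of dimension one is smooth, and lies in the smooth locus of $q$. It extends to a smooth proper family of curves $C_{g'}$ over a ball around $g$. For $g'\in G^1$ the fiber $\cW_{g'}$ is irreducible, so $C_{g'}$ is connected. Hence $C_g$ is connected, and $\cW_g$ is irreducible. A prime divisor of $\cW$ that does not dominate $G$ is therefore the pull-back of a divisor of $G$. It is principal, since ${\rm Pic}\,G=0$.

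Moreover $H^1(\widetilde\cW_{g'},\CC)$ injects into $H^1(C_{g'},\CC)$. Indeed, for a nonzero holomorphic one-form $\omega$, the integral of $i\omega\wedge\bar\omega$ on $C_{g'}$ equals its integral on $\widetilde\cW_{g'}$ against a power of the Fubini-Study form, which is positive. So the local system $H^1(\widetilde\cW_{g'})$ has no monodromy around the divisors of $G\setminus G^1$, and it is constant. By the global invariant cycle theorem, ${\rm Pic}^0(\widetilde\cW_{g'})$ is a fixed quotient $B$ of the Picard variety of a smooth compactification of $\widetilde\cW$.

\smallskip{\bf Fourth step: line bundles.} Let $M$ be a line bundle on $V$ whose class comes from $Z$. Put $L=M\boxtimes M^{-1}$ on $\cW$. Its rational class vanishes on $\cW_1$, hence on the nearby fibers. A power $L^k$ thus defines a morphism $G^1\to B$, which is constant because $G$ is rational. After a twist by a topologically trivial line bundle on $\widetilde\cW$, the bundle $L^k$ is then given by a divisor that does not dominate $G$. By the third step, the rational class of $L$ vanishes on the part of $\cW$ over $V_{\rm reg}\times V_{\rm reg}$.

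Fixing $x$, we see that $c_1(M)$ vanishes on the pull-back to $V_{\rm reg}$ of the principal bundle $G\to X$. So it is transgressed from $H^1(P,\QQ)$, that is, $c_1(M)=ah$ on $V_{\rm reg}$ for some $a\in\QQ$. On $S$, the difference $c_1(M)-ah$ is the class of an exceptional $\QQ$-divisor which is numerically trivial over $V$. This divisor is zero by the negativity lemma. \qed

\subsection{Isotropic grassmannians}

For the spaces of classical type we define $\mu(X)$ by the table below. Its last line covers the remaining grassmannians of isotropic $k$-planes in an orthogonal or symplectic space $\CC^{2k+l}$, with $k\ge2$ and $x=\max(l,k/2+1)$. The last column is explained in section 4.1.
$$\begin{array}{c|c|c}
X&\mu(X)&\beta(X)\\ \hline
\PP^n&n-1&1\\
\GG_{a,a+b},\ 2\le a\le b&ab-a&b\\
\LG_m&m(m-1)/2&m\\
\QQ_n&n-2&2\\
\mbox{isotropic}&k(x-2)&\le\max(k+l,2k)
\end{array}$$

\begin{coro}\label{mu}
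An irreducible subvariety $Z\subset X$ of codimension $c<\mu(X)/2$ contains a Lefschetz subvariety of dimension greater than $\mu(X)-2c$.
\end{coro}

\pf The first three lines are Proposition \ref{lef}. For the other two, $\dim X\ge kl+k(k-1)/2$. Applying the proposition to $Z\subset\GG_{k,2k+l}$ gives the value $k(l-2)$. On the other hand, a point of $Z$ lies on a lagrangian grassmannian or a spinor variety of $k$-planes contained in $X$. This meets $Z$ in codimension at most $c$, which gives the value $k(k-2)/2$. \qed

\section{Extension of filtrations}
\subsection{Zeros of vector fields}

Let $X=G/P$ have dimension at least three, with $P$ defined by the simple root $\alpha$. Let $\mathfrak n$ be the nilradical of $\pp$. We denote by $\beta(X)$ the largest rank of a root vector $e_\gamma$ acting on $\mathfrak n$, for $\gamma$ a simple root adjacent to $\alpha$. For a grassmannian, $\mathfrak n=\CC^a\otimes\CC^b$. In the isotropic case, $\mathfrak n$ is the sum of $\CC^k\otimes\CC^l$ and of $S^2\CC^k$ or $\wedge^2\CC^k$. This gives the last column of the table.

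\begin{lemm}\label{beta}
{\rm(i)} Consider the elements of $\pp$ whose zero locus in $X$ has codimension at most $\beta(X)$ at the base point. Their span contains $[\pp,\pp]$.

{\rm(ii)} A closed subvariety of dimension greater than $\beta(X)$ meets every closed subvariety of codimension at most two.
\end{lemm}

\pf (i) The span is an ideal of $\pp$. It contains the $e_\gamma$, because the Levi subgroup acts linearly on the big cell. So it contains every simple factor of the Levi subalgebra, then $e_\alpha$, and then $\mathfrak n$.

(ii) Effective classes are nonnegative combinations of Schubert classes. It thus suffices to show that a minimal coset representative $\sigma$ of length greater than $\beta(X)$ dominates each $s_\gamma s_\alpha$ in the Bruhat order. If it does not, $s_\gamma$ does not occur in $\sigma$. The inversions of $\sigma$ are then roots that involve $\alpha$ but not $\gamma$. They pair negatively with $\gamma$, so $e_\gamma$ is injective on the sum of their root spaces. Their number is therefore at most $\beta(X)$. \qed

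\subsection{Slope filtrations}

Let $S$ be a nonsingular connected projective variety, and $\pi:S\to X$ a morphism which is generically finite onto its image.

\medskip\noindent{\bf Definition}. A {\em slope filtration} of a vector bundle on $S$ is a finite increasing filtration by subbundles $F_w$, $w\in\QQ$, such that the $\QQ$-twist of $\gr_w$ by $wh$ is nef with numerically trivial determinant. It is {\em special} if each $\gr_w$ is an iterated extension of line bundles $\equiv-wh$.

\medskip On a smooth curve $C$ mapping to $S$, the bundle $\gr_w$ is then semistable of slope $-w\,(h\cdot C)$. If $h\cdot C>0$, we recover the Harder-Narasimhan filtration. In particular, a slope filtration is unique. The next argument is modelled on the proof of the Grauert-M\"ulich theorem.

\begin{prop}\label{ext}
Let $E$ be a vector bundle on $X$. Suppose that $\dim S>\beta(X)$ and that $\pi^*E$ has a special slope filtration. Then it is the pull-back of a filtration of $E$ by subbundles on an open set $U\supset\pi(S)$. For very general $g\in G$, the latter pulls back by $g\pi$ to a slope filtration.
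\end{prop}

\pf Let ${\rm Fl}\to X$ be the flag bundle of $E$ of the appropriate type. The filtration is a lift $S\to{\rm Fl}$ of $\pi$. The pull-back $\cN$ of the relative tangent bundle is filtered by the ${\rm Hom}(\gr_w,\gr_{w'})$ with $w<w'$, hence by duals of nef and big line bundles. Since $\dim S\ge2$, the Kawamata-Viehweg theorem gives $H^0(\cN)=H^1(\cN)=0$.

The scheme of lifts of the maps $g\pi$ is therefore \'etale over $G$ on an irreducible neighborhood $G'$ of our lift. Nefness passes to very general fibers \cite[Proposition 1.4.14]{pag}, so very general points of $G'$ are slope filtrations. By uniqueness, $G'\to G$ is birational, hence an open immersion. We obtain a morphism
$$\phi:G'\times S\to{\rm Fl}\quad\mbox{lifting}\quad(g,s)\mapsto g\pi(s).$$

We first show that $\phi(g,s)$ depends only on $g\pi(s)$ and $s$. Fix a very general $g$. Differentiating along the isotropy groups gives a map $\theta:\pi^*\pp\to\cN_g$, where $\pp$ now denotes the bundle of isotropy algebras. The bundle $\cN_g$ has no nonzero section on a curve that $\pi$ does not contract.

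Let $s$ be general, and let $\xi\in\pp_{\pi(s)}$ be as in Lemma \ref{beta}(i). Then $\xi$ is a section of $\pi^*\pp$ along such a curve through $s$, so $\theta(\xi)=0$. Hence $\theta$ factors through the trivial line bundle $\pp/[\pp,\pp]$, and vanishes. As $P$ is connected, $\phi$ descends to the image $U'$ of $G'\times S$ in $X\times S$, which is open.

We now remove the dependence on $s$. Consider a step $F_w$ of rank $k$, with $c_1(F_w)\equiv bh$. On $U'$ it defines a line subbundle of $\wedge^kE\boxtimes\cO_S$. This extends to a saturated subsheaf on $X\times S$, necessarily of the form $\cO_X(a)\boxtimes L^{-1}$. In particular $L$ is effective and $H^0(X,\wedge^kE(-a))\ne0$.

Restricting a section of $\wedge^kE(-a)$ to a very general translate of a curve of $S$ gives $a\le b$. Restricting the subsheaf to the graph of $\pi$, which lies in $U'$, gives $L\equiv(a-b)h$. So $L$ is trivial, and the subsheaf comes from $X$. Therefore $\phi$ descends to $U=G'\cdot\pi(S)$. \qed

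\subsection{A splitting criterion}

A slope filtration of a bundle of algebras is multiplicative, as one sees on curves. So its associated graded is again a bundle of algebras.

\begin{prop}\label{split}
Let $f:Y\to X$ be a covering, and suppose that $\dim S>\beta(X)$. Suppose that $\pi^*\cA$ has a special slope filtration, and that some fiber of $\gr\,\pi^*\cA$ is a complete intersection. Then the conclusions of Theorem A hold.
\end{prop}

\pf By Proposition \ref{ext}, $\cA$ has a multiplicative filtration on $U$. The general fiber of $\gr\,\cA$ is locally a complete intersection, since this condition is open. The isomorphism classes of the fibers are orbits of $H=\prod_wGL({\rm rk}\,\gr_w)$ in the space $M$ of graded multiplication tables.

We claim that this orbit is constant along $g\pi(S)$ for very general $g$. The bundle associated with $M$ is semistable of degree zero on every smooth curve mapping to $S$. So are the direct summands of its symmetric powers. As $H$ is reductive, a closed $H$-stable subset of $M$ therefore cuts out on $S$ the zero locus of a section of a bundle with the same property. Such a section vanishes everywhere or nowhere. The claim follows.

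Next, the orbit is constant on a dense open set $U_0\subset U$. Otherwise, Rosenlicht's theorem would give a nonconstant rational function on $X$, constant on very general translates of a curve. But such a translate meets its divisors of zeros and of poles, and avoids their intersection.

Take $U_0$ to be the whole locus of the general orbit, and let $A$ be the corresponding graded algebra. Then $U_0$ contains a translate of $\pi(S)$. By Lemma \ref{beta}(ii), its complement in $X$ has codimension at least three. So $U_0$ is simply connected, ${\rm Pic}\,U_0=\ZZ h$, and $H^1(U_0,\cO(k))=0$ for all $k$.

The structure group of $\gr\,\cA$ on $U_0$ reduces to a connected group of graded automorphisms of $A$, which is solvable by Theorem \ref{solv}. Each $\gr_w$ is thus filtered by line bundles, and splits. By semistability its summands are $\cO(-w)$. The filtration of $\cA$ splits as well, and the splitting extends to $X$:
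$$\cA\simeq\bigoplus_wA_w\otimes\cO_X(-w).$$
The multiplication is that of $A$, plus terms of lower weight.

Since $H^0(\cA)=\CC$, we have $A_0=\CC$ and $A_w=0$ for $w<0$. Hence $A=\CC[t_1,\ldots,t_r]/(g_1,\ldots,g_r)$, with $t_i$ of weight $a_i>0$ and $g_j$ of weight $b_j$. View $t_i$ as a section of $\cA(a_i)$. By induction on $w$, a monomial basis of $A_{\le w}$ is a basis of $F_w$. Now $g_j(t)$ is a section of $F_{b_j-1}(b_j)$, and expanding it in this basis gives a relation $G_j=0$ of the required form. The algebra defined by the $G_j$ is locally generated by $d$ monomials and surjects onto $\cA$. So it equals $\cA$. \qed

\section{Coverings of small degree}

In sections 5.1 and 5.2, $X$ is of classical type, and $f$ is a covering with
\begin{equation}\label{hyp}
16d\le\mu(X)-\beta(X).
\end{equation}

\subsection{The most degenerate fibers}

By \cite{df}, the bundle $f^*\cE$ is ample. Its rank is less than $n$, so the section given by evaluation vanishes at some point $y$. On the fiber through $y$, the trace is then $d$ times the evaluation at $y$. Hence $y$ is the only point of this fiber.

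Among such totally ramified points, let $Y_0$ be the closed set where the corank of $df$ takes its largest value $r$. On $Y_0$ the map $f$ is injective. The kernel $K$ and the cokernel $C$ of $df$ are vector bundles of rank $r$ on $Y_0$. As a quotient of $f^*T_X$, the bundle $C$ is globally generated.

Put $\bar R=R/\mm^{d+1}$ and $\JJ=(\mm\bar R)^{\oplus r}$. A {\em presentation} at $y\in Y_0$ is a surjection from $\bar R$ to the fiber algebra $\cA_{f(y)}\otimes\CC$, together with generators $\ph\in\JJ$ of its kernel. Presentations form a variety $\cP$ which is smooth over $Y_0$, since each of the two choices ranges over an open set of a vector bundle. The contact group
$$\cK=\Aut(\bar R)\ltimes GL_r(\bar R)$$
acts transitively on the fibers, and $\ph:\cP\to\JJ$ is equivariant. A presentation also determines bases of $K_y^*=\mm/\mm^2$ and of $C_y^*=I/\mm I$.

Let $H\subset\cK$ be a closed subgroup, and $W\subset\JJ$ an $H$-stable affine subspace. An {\em $(H,W)$-structure} on a variety $S$ over $Y_0$ is an equivariant morphism $\cP_S\to\cK/H$ whose fiber $\cQ$ over the base point satisfies $\ph(\cQ)\subset W$. It reduces the structure group of $K\oplus C$ to the image of $H$ in $GL_r\times GL_r$. The kernel of $\cK\to GL_r\times GL_r$ is unipotent. So each character $\chi$ of $H$ defines a line bundle $M_\chi$ on $S$, whose sections are the $\chi$-equivariant functions on $\cQ$.

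For a jet $\ph$ of degree $d$, let $W(\ph)\subset\JJ$ be the image of $\ph+J(\ph)^{\oplus r}$.

\begin{prop}\label{start}
There is an irreducible variety $S_0$, finite over $Y_0$, of dimension greater than $8d+\beta(X)$, with an $(H_0,W_0)$-structure such that:

{\rm(i)} $W_0=W(\ph)$ for some $\ph$, and $H_0$ is the identity component of its stabilizer;

{\rm(ii)} $H_0$ is solvable;

{\rm(iii)} $M_\chi\equiv\lambda(\chi)h$ for every character $\chi$, with $\lambda(\chi)\in\QQ$.
\end{prop}

\pf By Lemma \ref{J}(iii), $\dim W(\ph)$ is upper semicontinuous. Where it is constant, $W(\ph)$ depends continuously on $\ph$, with closed algebraic graph. Among the presentations with $\dim W(\ph)$ maximal, choose one for which the $\cK$-orbit of $W_0=W(\ph)$, in the variety of affine subspaces, has minimal dimension. Let $\Sigma\subset\JJ$ be the union of the subspaces in this orbit. By our choices and Lemma \ref{J}(ii), a presentation that lies in $\overline\Sigma$ lies in $\Sigma$. So the points with presentations in $\Sigma$ form a closed set $Z\subset Y_0$.

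The differential of $\cK\times W_0\to\JJ$ at $(1,\ph)$ has image $d\ph(\mm^{\oplus r})+(I+J)^{\oplus r}$. Its codimension in $\JJ$ is at most $\dim\Theta/(I+J)\Theta$. By Proposition \ref{key}, $\Sigma$ has codimension at most $4d$.

Near a point of $Z$, choose coordinates in which $f(x,z)=(\Phi(x,z),z)$ with $x\in\CC^r$. Send $(x_0,z)$ to the jet of $\Phi(x_0+x,z)-\Phi(x_0,z)$. A jet in $\overline\Sigma$ has degree at least $d$ and no linear part, so the preimage of $\overline\Sigma$ is $Z$. Hence $Z$ has codimension at most $4d$ in $Y$. By Corollary \ref{mu} and (\ref{hyp}), $f(Z)$ contains a Lefschetz subvariety $Z'$ of dimension greater than $8d+\beta(X)$. We identify $Z'$ with its preimage, which is homeomorphic to it.

Let $H$ be the stabilizer of $W_0$. The subspaces $W(\ph)$ define a continuous equivariant map $\cP_{Z'}\to\cK/H$. It lifts to $\cK/H_0$, because the associated $H/H_0$-covering of $Z'$ is trivial. Over the normalization $S_0$ of $Z'$ it is a morphism, by Zariski's main theorem. The $M_\chi$ come from topological line bundles on $Z'$, which gives (iii).

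Finally, a connected semisimple subgroup of $H_0$ fixes a point $\psi$ of the affine space $W_0$. By Lemma \ref{J}, $\psi$ is finite and has no linear part. Its stabilizer thus maps to $\Aut(R/(\psi))$ with unipotent kernel. By Theorem \ref{solv} the subgroup is trivial, which gives (ii). \qed

\subsection{Reduction to a constant fiber}

We now impose the remaining conditions on the jet one at a time. Most of them hold automatically, because they are sections of negative line bundles.

\begin{prop}\label{const}
Some irreducible subvariety of $S_0$, of codimension at most $8d$, carries an $(H,\{\psi\})$-structure refining the given one.
\end{prop}

\pf Choose a complete $H_0$-stable flag $V_0\supset V_1\supset\cdots\supset0$ in the direction $V_0$ of $W_0$. We construct irreducible subvarieties $S_i\subset S_0$ with $(H_i,W_i)$-structures $\cQ_i$. Here $W_i\subset W_0$ is a coset of $V_i$, and $H_i$ is its stabilizer in $H_0$.

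Consider the equivariant map from $\cQ_i$ to the affine line $W_i/V_{i+1}$. If its image is a single orbit, take for $W_{i+1}$ a point of this orbit, and put $S_{i+1}=S_i$.

Otherwise we call the index $i$ {\em costly}. The unipotent elements of $H_i$ then act trivially on the line. So $H_i$ has a fixed point, and acts through the character $\chi_i$ of $V_i/V_{i+1}$. Our map is a section of $M_{\chi_i}$ on $S_i$, and it is not identically zero. It also has a zero. Indeed, a nowhere vanishing section takes its values in a single orbit: this is clear if $\chi_i(H_i)=\CC^*$, and otherwise the section raised to the order of $\chi_i(H_i)$ is constant. Hence $\lambda(\chi_i)>0$. We take for $S_{i+1}$ a component of the zero divisor, and for $W_{i+1}$ the fixed point.

Since $\dim S_0\ge8d+2$, it suffices to prove the following: if $\dim S_i>0$, then at most $8d$ indices $k<i$ are costly.

A character of $H_0$ which is trivial on $H_i$ gives a trivial line bundle on $S_i$, so $\lambda$ kills it. Hence $\lambda$ lifts to a rational one-parameter subgroup of $H_i$. It fixes some $\psi\in W_i$. After conjugation in $\cK$ it is diagonal, with weights $-a_1,\ldots,-a_r$ on the variables and $b_1,\ldots,b_r$ on the target. Thus $\psi_j$ is quasi-homogeneous of degree $b_j$.

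On $S_0$ the bundle $C$ is filtered by line bundles $\equiv b_jh$. It is globally generated and $\dim S_0\ge r$, so the elementary symmetric functions of the $b_j$ are nonnegative. Hence all $b_j\ge0$. Let $A=R/(\psi)$. By Lemma \ref{weights}, the part of $A^{\oplus r}$ on which $\lambda$ has positive weight has dimension $\sum_j\dim A_{<b_j}\le8d$.

By Lemma \ref{J}(i), the kernel of $V_0\to A^{\oplus r}$ consists of the vectors $B\psi$, where $B$ is a matrix with entries in $\mm$. Note that $1+B$ is a unipotent element of $H_0$. If $B\psi\in V_k$, then $1+B\in H_k$. If moreover $k$ is costly, this element acts trivially on $W_k/V_{k+1}$, so $B\psi\in V_{k+1}$. Each costly index therefore contributes a one-dimensional graded piece, of positive weight, to the image of our flag in $A^{\oplus r}$. There are at most $8d$ of these. \qed

\begin{coro}\label{main}
Under the hypothesis {\rm(\ref{hyp})}, the conclusions of Theorem A hold.
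\end{coro}

\pf Let $S$ be a resolution of the subvariety just found, with its map $\pi$ to $X$. Then $\dim S>\beta(X)$. The algebra $\pi^*\cA$ has fiber $A=R/(\psi)$, and its structure group is the image $\bar H$ of $H$ in $\Aut(A)$. This group is trigonalizable, so $\bar H=D\ltimes U$ with $D$ diagonalizable and $U$ unipotent. As above, $\lambda$ lifts to $D$. Let $A_w$ be the subspace of $A$ of weight $-w$.

Let $H^+=DU^+$, where ${\rm Lie}\,U^+$ is the sum of the nonnegative weight spaces of ${\rm Lie}\,U$. Take a composition series $(U_i)$ of $U$, normal in $\bar H$. The quotient $H^+U_i/H^+U_{i+1}$ is either a point or an affine line whose character $\chi$ has $\lambda(\chi)<0$. In the second case, the obstruction to reducing the structure group lies in $H^1(S,M_\chi)$. This group vanishes by the Kawamata-Viehweg theorem. So the structure group reduces to $H^+$.

The group $H^+$ preserves the subspaces $A_{\le w}$. They define a special slope filtration of $\pi^*\cA$, whose associated graded has fiber $A$. Proposition \ref{split} applies. \qed

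\subsection{Proof of the theorems}

\noindent{\em Proof of Theorem A.} We have $n\ge160$. This excludes the exceptional groups, for which $n\le106$. By Corollary \ref{main}, it suffices to check that $\mu(X)-\beta(X)\ge n/5$. This is immediate for the first four lines of the table.

For the last line,
$$160\le n\le kl+k(k+1)/2\le2kx\le4x(x-1),$$
so $x>6.8$ and $kx\ge80$. Hence $4/x\le3/5$. Also $3/x+1/k\le3/5$: use $x>6.8$ if $k\ge7$, and $x\ge80/k$ if $2\le k\le6$. Therefore
$$\mu(X)-\beta(X)\ge kx-\max(3k+x,4k)\ge2kx/5\ge n/5.$$
\qed

\noindent{\em Proof of Theorem B.} Let $V$ be the total space of $\bigoplus_i\cO_X(a_i)$. It is open in $\overline V={\rm Proj}\,R_X[t_1,\ldots,t_r]$, where $R_X$ is the homogeneous coordinate ring of $X$. The $G_j$ have no common zero on $\overline V\setminus V$. Embed $\overline V$ by forms of sufficiently divisible degree $N$. The $G_j^{N/b_j}$ define a linear space $L$ of codimension $r$, with $\overline V\cap L=Y$ as sets.

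For a nonsingular locally closed $V$ and a small neighborhood $L_\varepsilon$ of $L$, the theorem of Goresky and MacPherson \cite[II.1.2]{gm} states that $\pi_i(V,V\cap L_\varepsilon)=0$ for $i\le\dim V-r$. Here $\dim V-r=n$. Moreover $V$ retracts onto $X$, and $V\cap L_\varepsilon=\overline V\cap L_\varepsilon$ retracts onto $Y$. \qed

\noindent{\em Proof of Theorem C.} In each case the hypothesis is (\ref{hyp}). So Corollary \ref{main} and the preceding proof apply. \qed

\subsection{Examples and a conjecture}

Let $n\ge3$. Let $B$ be a smooth curve with a very ample line bundle $L$ of degree $d$, such that $h^0(L)\ge n+1$. A general divisor $Y\subset X\times B$ in $|\cO_X(1)\boxtimes L|$ is nonsingular and connected. It is a covering of $X$ of degree $d$, because $n+1$ general hyperplane sections of $X$ have no common point.

If $B=\PP^1$ and $d=n$, then $b_2(Y)\ge2$, so the conclusion of Theorem B fails. If $B$ is elliptic and $d=n+1$, then $H^1(X,\cE^*)=H^1(Y,\cO_Y)\ne0$, so $\cE$ is not a sum of line bundles. Only the constants in our theorems can therefore be improved.

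A linear projection $\GG_{2,5}\to\PP^6$ has $d=n-1$ and $b_4=2$. Together with the embedded case \cite{deg}, this suggests the following statement, which our estimates do not reach.

\medskip\noindent{\bf Conjecture}. {\em The conclusions of Theorem A hold as soon as $d\le\dim X-2$.}

\begin{thebibliography}{99}
\bibitem{ac} E. Arrondo, J. Caravantes, {\em On the Picard group of low-codimension subvarieties}, arXiv:math/0511267.
\bibitem{cas} G. Casnati, {\em Covers of algebraic varieties III}, Trans. Amer. Math. Soc. {\bf350} (1998), 1359--1378.
\bibitem{deb} O. Debarre, {\em Th\'eor\`emes de connexit\'e pour les produits d'espaces projectifs et les grassmanniennes}, Amer. J. Math. {\bf118} (1996).
\bibitem{df} R. Du, X. Fang, {\em Debarre's ampleness conjecture for rational homogeneous spaces}, arXiv:2612.41786.
\bibitem{fuj} T. Fujita, {\em Triple covers by smooth manifolds}, J. Fac. Sci. Univ. Tokyo {\bf35} (1988).
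\bibitem{fh} W. Fulton, J. Hansen, {\em A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. {\bf110} (1979).
\bibitem{gm} M. Goresky, R. MacPherson, {\em Stratified Morse theory}, Springer, 1988.
\bibitem{kim} M. Kim, {\em A Barth-Lefschetz type theorem for branched coverings of Grassmannians}, J. Reine Angew. Math. {\bf470} (1996).
\bibitem{km} M. Kim, L. Manivel, {\em On branched coverings of some homogeneous spaces}, Topology {\bf38} (1999), 1141--1160.
\bibitem{laz} R. Lazarsfeld, {\em A Barth-type theorem for branched coverings of projective space}, Math. Ann. {\bf249} (1980), 153--162.
\bibitem{pag} R. Lazarsfeld, {\em Positivity in algebraic geometry I}, Springer, 2004.
\bibitem{lt} M. Lejeune-Jalabert, B. Teissier, {\em Cl\^oture int\'egrale des id\'eaux et \'equisingularit\'e}, Ann. Fac. Sci. Toulouse {\bf17} (2008).
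\bibitem{man} L. Manivel, {\em Vanishing theorems for ample vector bundles}, Invent. Math. {\bf127} (1997).
\bibitem{per} A. Perepechko, {\em On solvability of the automorphism group of a finite-dimensional algebra}, arXiv:1012.0237.
\bibitem{perrin} N. Perrin, {\em Small codimension subvarieties in homogeneous spaces}, arXiv:1005.0468.
\bibitem{sch} M. Schulze, {\em A solvability criterion for the Lie algebra of derivations of a fat point}, J. Algebra {\bf323} (2010).
\bibitem{deg} {\em On projective varieties of degree less than their dimension}, preprint, arXiv:2612.15357.
\end{thebibliography}
\end{document}
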